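\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\sA}{\mathscr A}
\newcommand{\K}{\mathscr K}
\newcommand{\sN}{\mathscr N}
\newcommand{\sE}{\mathscr E}
\newcommand{\sC}{\mathscr C}
\newcommand{\sH}{\mathscr H}
\newcommand{\sG}{\mathscr G}
\newcommand{\sT}{\mathscr T}
\newcommand{\sS}{\mathscr S}
\newcommand{\w}{\mathbf w}
\newcommand{\W}{\mathbf W}
\newcommand{\PP}{\mathbb P}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

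\begin{document}

\title[Two-sided heat kernel estimates]{Two-sided heat kernel estimates for hypoelliptic equations of H\"ormander type with drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove matching upper and lower bounds for the heat kernel of an arbitrary operator $\sum X_i^2+X_0$ satisfying the parabolic H\"ormander condition, on a compact manifold, on a Lie group, or more generally under a bounded geometry assumption. Such kernels may vanish on open sets, and they need not obey Gaussian lower bounds where they are positive. We show that the correct exponent is the least number of nondegenerate controlled arcs of bounded energy needed to join two points. We deduce that the Gaussian upper bound in terms of the control energy always holds, and that the Gaussian lower bound holds if and only if the system is locally controllable along the drift, uniformly at all scales. We also obtain explicit two-sided bounds for the kinetic Brownian motion.
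\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

This paper is concerned with the fundamental solution $p(x,y,t)$ of the evolution equation
\begin{equation}\label{K}
\K u\overset{def}{=}\sA u-\p_tu=0,\qquad \sA\overset{def}{=}\sum_{i=1}^mX_i^2+X_0.
\end{equation}
Here $X_0,\dots,X_m$ are smooth vector fields on an $N$-dimensional manifold $M$, and $X_1,\dots,X_m,X_0-\p_t$ satisfy the finite rank condition of H\"ormander \cite{Ho}. We are mainly interested in the case in which commutators with the drift $X_0$ cannot be neglected.

The model for this situation is the class
\begin{equation}\label{lin}
\sA u=\operatorname{tr}(Q\nabla^2u)+\langle Bx,\nabla u\rangle\qquad\text{in }\R^N,
\end{equation}
with constant matrices $Q\ge0$ and $B$, which contains Kolmogorov's operator \cite{Kol}. Garofalo and Tralli \cite{GT} write its kernel as
\begin{equation}\label{gauss}
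p(x,y,t)=\frac{c_N}{V(t)}\exp\Big(-\frac{m_t(x,y)^2}{4t}\Big),
\end{equation}
where $V$ is a volume function and $m_t$ a non-symmetric pseudo-distance. Their ultracontractive estimates and their Poincar\'e and Harnack inequalities all rest on this formula. The exponent in \eqref{gauss} has a meaning for every operator \eqref{K}. Consider the control system
\begin{equation}\label{ode}
\gamma'(s)=X_0(\gamma(s))+\sum_{i=1}^mh_i(s)X_i(\gamma(s)),
\end{equation}
call $\int|h|^2ds$ the \emph{energy} of the control $h$, and let $\sE(x,y,t)\in[0,\infty]$ be the infimum of the energies of the controls that steer $x$ to $y$ in time $t$. For \eqref{lin} one has $\sE=m_t^2/t$.

It is natural to ask what replaces \eqref{gauss} when no formula is available. When $X_0$ is a combination of $X_1,\dots,X_m$, the answer is given by the two-sided Gaussian bounds of Jerison and S\'anchez-Calle \cite{JS} and Kusuoka and Stroock \cite{KS}, which are the subelliptic counterpart of those of Aronson \cite{Ar}. Gaussian bounds are also known for operators modelled on \eqref{lin}, see Polidoro \cite{Po} and Delarue and Menozzi \cite{DM}. Lower bounds under other structural assumptions can be found in \cite{PP, BP, BK, Pi}.

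In general, however, $\sE$ is the wrong exponent. For $\sA=\p_{1}^2+x_1^2\p_{2}$ the origin can be steered to $(0,\ve)$ in unit time with energy $O(\ve)$, whereas the kernel at that point is exponentially small in $1/\ve$. Ben Arous and L\'eandre \cite{BL} discovered that a drift can make even $p(x,x,t)$ exponentially small as $t\to0^+$. They also proved that $p(x,y,t)>0$ exactly when $y$ is reached by a control whose covariance matrix is invertible. Two-sided bounds which capture such effects have been found for particular operators, notably by Cinti, Menozzi and Polidoro \cite{CMP} and by Cibelli, Polidoro and Rossi \cite{CPR}. To the best of our knowledge, no two-sided estimate for the whole class \eqref{K} has been available.

The purpose of this paper is to prove one. Call a trajectory of \eqref{ode} a \emph{step} if its energy is bounded by a fixed constant, and its covariance matrix is, up to a fixed constant, as large as its duration permits. Let $\sN(x,y,t)$ be the least number of consecutive steps, of total duration $t$, which lead from $x$ to $y$. We show that, on any bounded interval of time,
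\begin{equation}\label{main0}
\frac{1}{V(x,t)}\,e^{-C\sN(x,y,t)}\ \le\ p(x,y,t)\ \le\ \frac{C}{V(x,t)}\,e^{-\sN(x,y,t)},
\end{equation}
where $V$ is computed from the commutators as in Nagel, Stein and Wainger \cite{NSW}. There is no assumption of homogeneity, constant rank or controllability. The estimate holds for all $x$ and $y$, and in particular up to the boundary of the support of the kernel.

The lower bound in \eqref{main0} follows the classical method of Harnack chains. The main new point is the upper bound, which says that the best chain always gives the right answer. To prove it we cut the path of the diffusion into dyadic pieces, and replace each piece by one step with exactly the same end points. We then show that the number of pieces has an exponential tail, whose rate can be made as large as we wish. This last feature allows us to pass from probabilities to pointwise values.

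The paper is organised as follows. In Section \ref{sec2} we introduce the relevant geometry and state \eqref{main0} precisely, see Theorem \ref{T:main}. Section \ref{sec3} contains the facts on controls and rough paths that we need. In Section \ref{sec4} we prove a Harnack inequality and the lower bound, and in Section \ref{sec5} the upper bound. In Section \ref{sec6} we show that the Gaussian upper bound with exponent $\sE$ is always true, and we characterise the operators for which the Gaussian lower bound holds, see Theorem \ref{T:gauss}. Finally, in Section \ref{sec7} we compute $\sN$ for the kinetic Brownian motion, see Theorem \ref{T:kbm}.

\section{The geometry of $\sA$ and the main theorem}\label{sec2}

In this section we state our hypothesis and our main result, and we explain how to reduce matters to unit time.

\subsection{The volume function}
Let $M$ be connected and without boundary, and let $\mu$ be a smooth positive measure on $M$. Give weight one to $X_1,\dots,X_m$ and weight two to $X_0$. For a fixed integer $r\ge1$, let $Z_1,\dots,Z_q$ be the list of all commutators
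\[
[X_{i_1},[X_{i_2},\dots,[X_{i_{k-1}},X_{i_k}]\dots]],\qquad k\ge1,\quad i_k\ne0,
\]
of total weight at most $r$, and let $d_j$ be the weight of $Z_j$. For $\tau>0$ we define a quadratic form on covectors by
\[
G_\tau(x)=\sum_{j=1}^q\tau^{d_j}Z_j(x)\otimes Z_j(x).
\]
We write $Y=X_0+\p_t$ and $U_\delta=\{(z,s)\in\R^N\times\R\mid |z|<\delta,\ |s|<\delta\}$. Our standing assumption is a uniform version of H\"ormander's condition.

\medskip
\noindent\textbf{Hypothesis (H).} \emph{There exist $r\geq1$, $\eta\in(0,1/4]$ and, for every $x\in M$, a smooth family of embeddings $\vf^x_s:\{|z|<\eta\}\to M$, $|s|<\eta$, with $\vf_0^x(0)=x$, such that in the coordinates $U_\eta\ni(z,s)\mapsto(\vf^x_s(z),s)\in M\times\R$ the following hold uniformly in $x$:}
\begin{itemize}
\item[(i)] \emph{the coefficients of $X_1,\dots,X_m,Y$ are bounded, and so is each of their derivatives;}
\item[(ii)] \emph{$G_1\ge cI_N$ for some $c>0$;}
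\item[(iii)] \emph{$d\mu\,dt=e^{\psi}dz\,ds$, and each derivative of $\psi$ of positive order is bounded.}
\end{itemize}
\medskip

If $M$ is compact, (H) is just H\"ormander's condition for $\K$. The same is true for left-invariant vector fields on a Lie group with a left Haar measure, and for the class \eqref{lin}, where one takes $\vf_s^x(z)=e^{sB}x+z$.

We fix $T>0$ once and for all. A constant is called \emph{structural} if it depends only on $N,m,r,\eta,T$ and the bounds in (H). The letters $c,C$ denote positive structural constants, which may also depend on the parameters named in each statement. We write $a\asymp b$ when $ca\le b\le Ca$.

The form $G_\tau$ is dual to a Riemannian metric $g_\tau$, whose distance we denote by $d_\tau(\cdot,\cdot)$. The \emph{volume function} is defined by
\[
d\mu=V(\cdot,\tau)\,d\mathrm{vol}_{g_\tau}.
\]
Thus $V=(\det G_\tau)^{1/2}$ in coordinates in which $\mu$ is Lebesgue measure. It is increasing in $\tau$, and
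\begin{equation}\label{scales}
G_\tau\ge\tau^rG_1,\qquad d_\tau(x,y)\le\tau^{-r/2}d_1(x,y)\qquad\text{for }0<\tau\le1.
\end{equation}
When $\tau=1$ we simply write $G,g,d$ and $V(x)$. In the charts of (H) the metric $g$ is comparable to the Euclidean one, $e^\psi\asymp V(x)$, and $g$ and $\log V$ have bounded derivatives. The changes of charts are isometries, and therefore they too have bounded derivatives.

We denote by $\xi_t$ the diffusion generated by $\sA$. It does not explode, see Lemma \ref{L:flow} below. By \cite{Ho} it has a smooth transition density $p(x,y,t)$ with respect to $\mu$.

\subsection{Steps}
Given $h\in L^2([0,\tau];\R^m)$, let $\Phi_s$ be the flow of \eqref{ode}, and write $(\Phi_s^*Z)(x)=D\Phi_s(x)^{-1}Z(\Phi_s(x))$. The \emph{covariance} of $h$ at $x$ is the quadratic form
\begin{equation}\label{cov}
\sC(x,h)=\sum_{i=1}^m\int_0^\tau(\Phi_s^*X_i)(x)\otimes(\Phi_s^*X_i)(x)\,ds.
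\end{equation}
This is the controllability Gramian of the linearised system, also known as the reduced Malliavin matrix.

\begin{definition}\label{D:step}
Let $\la\ge1$. The trajectory $s\mapsto\Phi_s(x)$, $0\le s\le\tau$, is a \emph{$\la$-step} of duration $\tau$ from $x$ to $\Phi_\tau(x)$ if
\[
\int_0^\tau|h|^2ds\le\la\qquad\text{and}\qquad\sC(x,h)\ge\la^{-1}G_\tau(x).
\]
We denote by $\sN_\la(x,y,t)$ the least number of consecutive $\la$-steps, of total duration $t$, which lead from $x$ to $y$. If there is no such chain, we set $\sN_\la(x,y,t)=\infty$.
\end{definition}

\begin{theorem}[Two-sided estimate]\label{T:main}
Assume \emph{(H)}. There exists a structural $\la_0$ such that, for every $\la\ge\la_0$, one has with a constant $C=C(\la)$
\begin{equation}\label{main}
\frac{e^{-C\sN_\la(x,y,t)}}{V(x,t)}\le p(x,y,t)\le\frac{C\,e^{-\sN_\la(x,y,t)}}{V(x,t)}
\end{equation}
for all $x,y\in M$ and $0<t\le T$.
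\end{theorem}

The two inequalities are proved in subsections \ref{SS:lower} and \ref{SS:upper}. Since $\sN_\la\ge1$, the theorem implies that the functions $\sN_\la$, $\la\ge\la_0$, are comparable to each other. The choice of $\la$ is therefore immaterial.

\begin{remark}
For the class \eqref{lin} the covariance equals $\int_0^\tau e^{-sB}Qe^{-sB^*}ds$ for every control, and it is comparable to $G_\tau$. Hence, for large $\la$, we have $\sN_\la=\max\{1,\lceil\sE/\la\rceil\}$, and \eqref{main} reduces to \eqref{gauss} up to constants.
\end{remark}

\subsection{Reduction to unit time}
The following is a form of the scaling theorem of \cite{NSW}.

\begin{lemma}\label{L:scale}
For $0<\tau\le T$, the vector fields $\tau X_0,\sqrt\tau X_1,\dots,\sqrt\tau X_m$ satisfy \emph{(H)} with the same $r$, and with structural constants independent of $\tau$.
\end{lemma}

\begin{proof}
For $1\le\tau\le T$ it suffices to rescale $s$ and reduce $\eta$. Let $\tau\le1$. We use the theorem of \cite{NSW} in the quantitative form of \cite[Theorem 4.1]{St}, which gives the following. Suppose that vector fields $W_j$ with degrees $e_j\geq 1$ span the tangent space on a Euclidean ball, and that $[W_i,W_j]=\sum_{e_k\le e_i+e_j}c_{ij}^kW_k$. Among the fields $\tau^{e_j/2}W_j$ choose a basis of maximal determinant at the centre. Then its exponential map is a diffeomorphism on a ball of fixed radius, and the pull-backs of all the $\tau^{e_j/2}W_j$ span uniformly and are bounded in every $C^k$. The constants depend only on the dimension, on the number and the degrees of the fields, on the radius of the original ball, and on $C^k$ bounds for $W_j$ and $c_{ij}^k$.

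We apply this in the chart centred at $x$ to $Y,Z_1,\dots,Z_q$, with degrees $2,d_1,\dots,d_q$. The commutation relations follow from the Jacobi identity when the total weight is at most $r$, and from (i) and (ii) otherwise. Every basis contains $Y$, since the $Z_j$ have no time component. The new chart is therefore
\[
(z,s)\longmapsto\exp\Big(s\tau Y+\sum_{k=1}^Nz_k\tau^{d_{j_k}/2}Z_{j_k}\Big)(x,0),
\]
and its time component is $\tau s$. This gives (i) and (ii). If $W$ is one of the scaled fields and $e^\psi$ is the new density, then $W\psi$ is the difference between the divergence of $W$ with respect to $d\mu\,dt$ and its divergence with respect to $dz\,ds$. Both are bounded together with their derivatives along the scaled fields, and (iii) follows.
\end{proof}

The objects $G,d,V$ of the scaled system are $G_\tau,d_\tau,V(\cdot,\tau)$, and its kernel is $p(x,y,\tau s)$. The substitution $h\mapsto\sqrt\tau\,h(\tau\,\cdot)$ preserves end points, energy and covariance. Consequently, \emph{any statement proved for unit time with structural constants holds at every time scale $\tau\le T$.}

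For instance, (H) gives $|X_i\log V|\le C$ for $0\le i\le m$, because $X_0\log V=Y\log V$. Hence, along any trajectory of \eqref{ode},
\begin{equation}\label{vol}
\Big|\log\frac{V(\gamma(s),t)}{V(\gamma(0),t)}\Big|\le C\big(1+\|h\|_{L^2(0,t)}\big),\qquad 0\le s\le t\le T.
\end{equation}

We also recall the quantitative form of hypoellipticity \cite{Ho, Kohn}. Let $0<\delta\le\eta$, and suppose that, in one of the charts, $u$ is annihilated in $U_\delta$ either by $\sum X_i^2+Y$ or by its formal adjoint with respect to $d\mu\,dt$. Then
\begin{equation}\label{hypo}
\|u\|_{C^1(U_{\delta/2})}\le C(\delta)\|u\|_{L^1(U_\delta)}.
\end{equation}
The constant is structural for fixed $\delta$, since the subelliptic estimates involve only finitely many derivatives of the coefficients and the lower bound in the rank condition.

\begin{lemma}\label{L:C1}
For all $x,y\in M$, the functions
\[
(z,s)\mapsto p(x,\vf_s^y(z),1+s)\qquad\text{and}\qquad(z,s)\mapsto p(\vf_s^x(z),y,1-s)
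\]
have norm at most $C/V(y)$ in $C^1(U_{\eta/2})$.
\end{lemma}

\begin{proof}
For $t\ge1/2$ the function $p(x,\vf_s^y(z),t+s)$ solves the adjoint equation. Its norm in $L^1(U_\eta)$ is at most $C/V(y)$, because $\int p(x,\cdot,t+s)d\mu\le1$. Thus \eqref{hypo} proves the first claim, and also that $p(\cdot,y,t)\le C/V(y)$ for $t\ge1/2$. The second function is therefore bounded by $C/V(y)$. It is annihilated by $\sum X_i^2+Y$, and we apply \eqref{hypo} again.
\end{proof}

\section{Controls and rough paths}\label{sec3}

Lyons' theory of rough paths allows us to treat controls and Brownian paths on the same footing. Our references for it are \cite{FV, FH}. Throughout this section the time interval is $[0,1]$.

Let $\Omega$ be the set of paths $\w$ in the free nilpotent group of step two over $\R^m$ which start at the identity and satisfy
\[
[\w]\overset{def}{=}\sup_{s<t}\frac{d_{cc}(\w_s,\w_t)}{|t-s|^{9/20}}<\infty,
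\]
where $d_{cc}$ is the Carnot-Carath\'eodory distance. We endow $\Omega$ with the inhomogeneous H\"older distance of the smaller exponent $2/5$, denoted by $\dist$. A control $h\in\sH=L^2([0,1];\R^m)$ is identified with the lift of its primitive, so that $[h]\le\|h\|_2$. Let $W$ be a Brownian motion in $\R^m$ with generator $\Delta$, and let $\W$ be its Stratonovich lift. We use the following facts, see \cite[Chapters 8, 9 and 13]{FV}.
\begin{itemize}
\item[(R1)] The sets $\{[\w]\le R\}$ are compact, and $\sH$ is dense in $\Omega$.
\item[(R2)] The addition in $\sH$ extends to a map $\Omega\times\sH\ni(\w,k)\mapsto\w+k\in\Omega$, which is Lipschitz on bounded sets.
\item[(R3)] One has $\mathbb E\,e^{[\W]}<\infty$, and the law of $\W$ charges every ball of $\Omega$. For $k\in\sH$, the lift of $W+\int_0^\cdot k$ is almost surely $\W+k$.
\end{itemize}
We write $\Phi_s^{\w}$ for the flow of $d\gamma=X_0(\gamma)ds+\sum X_i(\gamma)d\w^i$, and define $\sC(x,\w)$ by \eqref{cov}. The diffusion started at $x$ is $\xi_s=\Phi_s^{\W}(x)$.

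\begin{lemma}\label{L:flow}
Let $[\w]\le R$ and $x\in M$. The flow $\Phi_s=\Phi_s^{\w}$ is defined on $[0,1]$, and the norms of $D\Phi_s(x)$ and of its inverse, measured with $g$, are at most $C(R)$. The map $\sH\ni k\mapsto\Phi_1^{\w+k}(x)$ is $C^1$, and its differential at the origin is
\begin{equation}\label{duhamel}
L_{\w}k=D\Phi_1(x)\sum_{i=1}^m\int_0^1(\Phi_s^*X_i)(x)\,k_i(s)\,ds.
\end{equation}
On a ball of radius $c(R)$ about $\w$, the quantities $\Phi_1(x)$, $L$ and $\sC(x,\cdot)$, read in the charts centred at $x$ and at $\Phi_1^{\w}(x)$, are $C(R)$-Lipschitz functions of the driving path.
\end{lemma}

\begin{proof}
For vector fields in Euclidean space which are bounded with all their derivatives, the flow, its Jacobian and the inverse Jacobian are Lipschitz in the initial point and in the driving path, uniformly on bounded sets of paths, and \eqref{duhamel} holds. See \cite[Chapters 10 and 11]{FV} and \cite[Chapters 8 and 11]{FH}.

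We apply this in the charts of (H), with time as an additional coordinate. There is $\ell=\ell(R)>0$ such that a solution which starts in $\{|z|<\eta/4\}$, and is driven by a path at distance at most one from $\w$, remains in $\{|z|<\eta/2\}$ for a time $\ell$. Divide $[0,1]$ into $\lceil1/\ell\rceil$ equal intervals, and use on each of them the chart centred at the position of $\Phi_s^{\w}(x)$ at its left end point. Near $(x,\w)$ the flow is then a composition of boundedly many Euclidean flows and changes of charts. The assertions follow from the chain rule, \eqref{cov} and \eqref{duhamel}.
\end{proof}

The next lemma is a quantitative open mapping theorem. It is used for both inequalities in \eqref{main}.

\begin{lemma}\label{L:open}
Given $R,\kappa>0$, there exist $\delta,\rho\in(0,1]$ and $C$ with the following property. Suppose that $[\w]\le R$ and $\sC(x,\w)\ge\kappa G(x)$. Then there is an $N$-dimensional subspace $F\subset\sH$ such that, whenever $\dist(\w,\w')\le\delta$, the map
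\[
f(k)=\Phi_1^{\w'+k}(x),\qquad k\in F_\rho=\{k\in F\mid\|k\|_2\le\rho\},
\]
is $C$-Lipschitz, and its image contains every $y$ with $d(y,\Phi_1^{\w}(x))\le\delta$. Moreover, $\sC(x,\w'+k)\ge\frac\kappa2G(x)$ for $k\in F_\rho$.
\end{lemma}

\begin{proof}
We work in the chart centred at $\Phi_1^{\w}(x)$. By Lemma \ref{L:flow},
\[
L_{\w}L_{\w}^*=D\Phi_1(x)\,\sC(x,\w)\,D\Phi_1(x)^*\ge a^2I_N
\]
for some $a=a(R,\kappa)>0$. On $F=(\ker L_{\w})^\perp$ we thus have $|L_{\w}k|\ge a\|k\|_2$. By (R2) and Lemma \ref{L:flow} we can fix $\rho$ so small that, for $\dist(\w,\w')\le\rho$ and $k\in F_\rho$, the last assertion holds and $\|Df(k)-L_{\w}|_F\|\le a/2$. Then $f$ is Lipschitz, and by the contraction principle $f(F_\rho)$ contains the ball of radius $a\rho/2$ about $f(0)$. Since $|f(0)|\le C\dist(\w,\w')$, it remains to take $\delta\le\rho$ small enough.
\end{proof}

As a consequence, a nondegenerate rough trajectory can be replaced by a single step.

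\begin{lemma}\label{L:replace}
Given $R,\kappa>0$, there exist $\delta>0$ and $\la\ge1$ such that, if $[\w]\le R$, $\sC(x,\w)\ge\kappa G(x)$ and $d(y,\Phi_1^{\w}(x))\le\delta$, then there is a $\la$-step of duration one from $x$ to $y$.
\end{lemma}

\begin{proof}
Take $\delta$ from Lemma \ref{L:open}. By (R1), there are finitely many controls $h^1,\dots,h^l$, depending only on $m$, $R$ and $\delta$, such that each $\w$ with $[\w]\le R$ is within distance $\delta$ of some $h^j$. Lemma \ref{L:open} with $\w'=h^j$ gives a control $h^j+k$ which steers $x$ to $y$. Its energy is at most $(1+\max_j\|h^j\|_2)^2$, and its covariance is at least $\frac\kappa2G(x)$.
\end{proof}

We close the section by showing that most Brownian paths are nondegenerate. The argument is that of Hairer and Pillai \cite{HP}.

\begin{lemma}\label{L:norris}
For every $\ve>0$ there exist a Borel set $\sG\subset\Omega$, independent of the vector fields, and $\kappa=\kappa(\ve)>0$, such that $\PP(\W\notin\sG)\le\ve$, and $\sC(x,\w)\ge\kappa G(x)$ for all $x\in M$ and $\w\in\sG$.
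\end{lemma}

\begin{proof}
Let $\sG$ be the set of $\w$ with $[\w]\le R_0$ whose first level $w$ has the following property: for each unit vector $v$, each $s\in[0,1]$ and each $0<\ell\le1/2$, there is $t\in[0,1]$ such that $|t-s|\le\ell$ and $|\langle v,w_t-w_s\rangle|\ge\ell^{3/5}/R_0$. Brownian motion has this property almost surely with some $R_0$, see \cite[Chapter 6]{FH}. Hence $\PP(\W\notin\sG)\le\ve$ if $R_0$ is large.

The deterministic Norris lemma, \cite[Theorem 3.1]{HP} or \cite[Chapter 6]{FH}, states that if $\w\in\sG$ and $df=b\,ds+\sum a_i\,d\w^i$, then
\begin{equation}\label{norris}
\|b\|_\infty+\sum_i\|a_i\|_\infty\le C\|f\|_\infty^\nu.
\end{equation}
Here $\nu>0$ is fixed, and $C$ depends only on $R_0$ and on bounds for the H\"older norm of $b$ and for the norms of the $a_i$ as controlled paths.

Let $\zeta$ be a covector at $x$ with $G(x)(\zeta)=1$. For a commutator $Z$ put $f_Z(s)=\langle\zeta,(\Phi_s^*Z)(x)\rangle$. Then
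\[
df_Z=f_{[X_0,Z]}\,ds+\sum_{i=1}^mf_{[X_i,Z]}\,d\w^i.
\]
Since $[X_0,Z]=[Y,Z]$, the commutators which occur are bounded with their derivatives in the charts. As in the proof of Lemma \ref{L:flow}, the $f_Z$ therefore have bounded norms as controlled paths. Now $\sum_jf_{Z_j}(0)^2=1$, so at most $r$ applications of \eqref{norris} give $\max_{1\le i\le m}\|f_{X_i}\|_\infty\ge c$. These functions are uniformly H\"older continuous, and we conclude that $\sC(x,\w)(\zeta)=\sum_i\int_0^1f_{X_i}^2ds\ge\kappa$.
\end{proof}

\section{A Harnack inequality and the lower bound}\label{sec4}

In \cite[Theorem 5.4]{GT} a Harnack inequality is obtained by integrating an estimate of Li-Yau type along an optimal trajectory. For general operators, Harnack inequalities on compact subsets of the interior of the attainable set were proved by Kogoj and Polidoro \cite{KP}. We need a version whose constant is the same for all steps, at all points and scales. We begin with a uniform form of the positivity criterion of \cite{BL}, whose idea of proof we follow.

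\begin{lemma}\label{L:pos}
If there is a $\la$-step of duration $\tau\le T$ from $x$ to $y$, then $p(x,y,\tau)\ge c(\la)/V(y,\tau)$.
\end{lemma}

\begin{proof}
We may assume $\tau=1$. Let $h$ be the control, and apply Lemma \ref{L:open} with $\w=h$. By (R1) and (R3), $\PP(\dist(\W,h)\le\delta)\ge2a$ for some $a>0$ which depends only on $m$, $\la$ and $\delta$. Let $e_1,\dots,e_N$ be an orthonormal basis of $F$. The law of the vector $\Xi=(\int_0^1e_j\cdot dW)_{1\le j\le N}$ does not depend on $F$. For a suitable $K=K(a,N)$, the event
\[
\mathscr U=\{\dist(\W,h)\le\delta,\ |\Xi|\le K\}
\]
thus has probability at least $a$.

Let $A$ be a Borel subset of the ball of radius $\delta$ about $y$. For $k\in F_\rho$, the Cameron-Martin formula gives
\begin{align*}
\PP(\xi_1\in A)&=\mathbb E\Big[\mathbf 1_A(\Phi_1^{\W+k}(x))\exp\Big(-\frac12\int_0^1k\cdot dW-\frac14\|k\|_2^2\Big)\Big]\\
&\ge e^{-K-1}\,\mathbb E\big[\mathbf 1_{\mathscr U}\mathbf 1_A(\Phi_1^{\W+k}(x))\big].
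\end{align*}
On $\mathscr U$, the set $\{k\in F_\rho\mid\Phi_1^{\W+k}(x)\in A\}$ is mapped onto $A$ by a $C$-Lipschitz map. Its Lebesgue measure is therefore at least $c\,\mathrm{vol}_g(A)$. Integrating over $k\in F_\rho$, we find $\PP(\xi_1\in A)\ge c\,\mathrm{vol}_g(A)$. We conclude by letting $A$ shrink to $y$.
\end{proof}

\begin{proposition}[Harnack inequality along a step]\label{P:harnack}
Suppose that there is a $\la$-step of duration $\tau\le T$ from $x$ to $y$, and let $t\ge\tau$. Then every solution $u\ge0$ of $\K u=0$ in $M\times(0,\infty)$ satisfies
\begin{equation}\label{h1}
u(y,t)\le C(\la)\,u(x,t+\tau).
\end{equation}
Moreover, for every $o\in M$,
\begin{equation}\label{h2}
p(o,x,t)\le C(\la)\,p(o,y,t+\tau).
\end{equation}
\end{proposition}

\begin{proof}
We may assume $\tau=1$. By \eqref{vol}, $V(x)\asymp V(y)$. Lemmas \ref{L:pos} and \ref{L:C1} then give $\delta=\delta(\la)>0$ such that, for $(z,s)\in U_\delta$,
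\[
p(x,\vf^y_s(z),1+s)\ge\frac c{V(y)},\qquad p(\vf_s^x(z),y,1-s)\ge\frac c{V(x)}.
\]
Since $u(\xi_s,t+1-s)$ is a nonnegative local martingale, we have for $|s|<\delta$
\[
u(x,t+1)\ge\int_Mp(x,\cdot,1+s)\,u(\cdot,t-s)\,d\mu\ge c\int_{|z|<\delta}u(\vf_s^y(z),t-s)\,dz.
\]
The last integrand is annihilated by $\sum X_i^2+Y$. Integrating in $s$ and using \eqref{hypo}, we obtain \eqref{h1}. Similarly,
\[
p(o,y,t+1)=\int_Mp(o,\cdot,t+s)\,p(\cdot,y,1-s)\,d\mu\ge c\int_{|z|<\delta}p(o,\vf_s^x(z),t+s)\,dz,
\]
and \eqref{h2} follows from \eqref{hypo} for the adjoint equation.
\end{proof}

Iteration of \eqref{h1} gives the following global inequality.

\begin{corollary}
Let $u\ge0$ solve $\K u=0$ in $M\times(0,\infty)$. If $0<t-s\le\min\{s,T\}$ and $\sN_\la(x,y,t-s)<\infty$, then
\[
u(y,s)\le u(x,t)\,e^{C(\la)\sN_\la(x,y,t-s)}.
\]
\end{corollary}

\subsection{Proof of the lower bound in Theorem \ref{T:main}}\label{SS:lower}
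Suppose that $n=\sN_\la(x,y,t)<\infty$. Let $x=x_0,x_1,\dots,x_n=y$ be the end points of a chain of steps, with durations $\tau_1,\dots,\tau_n$. These durations need not be comparable, and for this reason we start from the \emph{longest} step, say the $j$-th. The energy of the chain is at most $\la n$. Lemma \ref{L:pos}, the monotonicity of $V$ and \eqref{vol} give
\[
p(x_{j-1},x_j,\tau_j)\ge\frac c{V(x_j,\tau_j)}\ge\frac c{V(x_j,t)}\ge\frac{e^{-Cn}}{V(x,t)}.
\]
We add the steps $j-1,\dots,1$ by applying \eqref{h1} to $u=p(\cdot,x_j,\cdot)$. We then add the steps $j+1,\dots,n$ by applying \eqref{h2} with $o=x$. At each stage the time already accumulated is at least $\tau_j$, so Proposition \ref{P:harnack} applies. We obtain $p(x,y,t)\ge C^{1-n}p(x_{j-1},x_j,\tau_j)$, which completes the proof. \qed

\section{A dyadic decomposition and the upper bound}\label{sec5}

Counting the intervals of a random partition has proved useful for the integrability of rough flows, see Cass, Litterer and Lyons \cite{CLL}. Here the pieces must be both bounded and nondegenerate at their own scale. We obtain them by a dyadic stopping rule.

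For a dyadic interval $I\subset[0,1]$, let $\W^I$ be the increment of $\W$ over $I$, brought to $[0,1]$ by Brownian scaling. It has the same law as $\W$, and non-overlapping intervals give independent paths. Fix $\ve,R>0$, and let $\sG$ be the set in Lemma \ref{L:norris}.

\begin{definition}
A dyadic interval $I$ is \emph{good} if $[\W^I]\le R$, and $\W^J\in\sG$ for at least one of the two halves $J$ of $I$. Otherwise it is \emph{bad}. We denote by $\sT$ the set of bad intervals all of whose dyadic ancestors are bad.
\end{definition}

If $\#\sT=k<\infty$, then the maximal good intervals form a partition of $[0,1]$ into $k+1$ pieces, each of length at least $2^{-k}$. The next proposition is the key estimate.

\begin{proposition}\label{P:tree}
For every $A>0$ one can choose $\ve$ and $R$, depending only on $A$ and $m$, so that
\[
\PP(\#\sT\ge n)\le e^{-An}\qquad\text{for all }n\ge1.
\]
\end{proposition}

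\begin{proof}
Call a \emph{tree} a family of dyadic subintervals of $[0,1]$ which contains the ancestors of each of its members. If $\#\sT\ge n$, then $\sT$ contains a tree with exactly $n$ elements. The number of such trees is the $n$-th Catalan number, which is at most $4^n$. We fix one of them, $\sS$, and estimate the probability that all its members are bad.

Let $\p\sS$ be the set of those halves of members of $\sS$ which are not in $\sS$. It consists of $n+1$ intervals which partition $[0,1]$, so the paths $\W^J$, $J\in\p\sS$, are independent. Each $I\in\sS$ is a union of members of $\p\sS$. By the triangle inequality for $d_{cc}$, the H\"older seminorm on $I$ is at most the sum of the seminorms on these pieces. After scaling, and with $\theta=\frac12-\frac9{20}>0$, this reads
\[
[\W^I]\le\sum_{J\in\p\sS,\ J\subset I}\Big(\frac{|J|}{|I|}\Big)^{\theta}[\W^J].
\]
Each $J$ has at most one ancestor in each generation. With $c_\theta=\sum_{k\ge1}2^{-k\theta}$, we infer
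\begin{equation}\label{carleson}
\sum_{I\in\sS}[\W^I]\le c_\theta\sum_{J\in\p\sS}[\W^J].
\end{equation}

Suppose now that all the members of $\sS$ are bad. One possibility is that $\W^J\notin\sG$ for at least $n/2$ of the intervals $J\in\p\sS$. This has probability at most $2^{n+1}\ve^{n/2}$. Otherwise, $\W^J\in\sG$ for at least $n/2$ of them. These have at least $n/4$ distinct parents $I\in\sS$, and since the parents are bad they must satisfy $[\W^I]>R$. By \eqref{carleson} we then have $\sum_{J\in\p\sS}[\W^J]\ge nR/(4c_\theta)$. Using independence and Chebyshev's inequality, we conclude that
\[
\PP(\#\sT\ge n)\le4^n\Big(2^{n+1}\ve^{n/2}+\big(\mathbb E\,e^{[\W]}\big)^{n+1}e^{-nR/(4c_\theta)}\Big).
\]
It suffices to take $\ve$ small and $R$ large.
\end{proof}

From now on $\ve$ and $R$ are those which correspond to $A=2rN+2$.

\begin{lemma}\label{L:good}
There exist structural $\la_0\ge1$ and $\delta>0$ such that the following holds almost surely. If $I=[a,b]$ is good, $\tau=b-a$ and $d_\tau(y,\xi_b)\le\delta$, then there is a $\la_0$-step of duration $\tau$ from $\xi_a$ to $y$.
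\end{lemma}

\begin{proof}
By scaling we may assume $I=[0,1]$. Let $J=[s,s+\frac12]$ be a half with $\W^J\in\sG$. By Lemma \ref{L:norris} at the scale $1/2$, and by \eqref{scales}, the covariance over $J$, based at $\xi_s$, is at least $2^{-r}\kappa G(\xi_s)$. By \eqref{cov}, $\sC(\xi_0,\W)$ dominates the pull-back of this form under $D\Phi_s(\xi_0)$. Since $[\W]\le R$, Lemma \ref{L:flow} gives $\sC(\xi_0,\W)\ge cG(\xi_0)$. We now apply Lemma \ref{L:replace}.
\end{proof}

\subsection{Proof of the upper bound in Theorem \ref{T:main}}\label{SS:upper}
We may assume $t=1$. Since $\sN_\la\le\sN_{\la_0}$, it is enough to consider $\sN=\sN_{\la_0}(x,y,1)$. We reduce $\delta$, if necessary, so that the ball of radius $\delta$ about $y$ lies in $\vf_0^y(\{|z|<\eta/2\})$.

Let $n$ be an integer with $1\le n<\sN$, and let $D$ be the ball of radius $\rho=\delta e^{-2rn}$ about $y$. We claim that
\begin{equation}\label{smallball}
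\PP(\xi_1\in D)\le e^{-An}.
\end{equation}
Indeed, suppose that $\xi_1\in D$ and $\#\sT<n$. Then $[0,1]$ is partitioned into at most $n$ good intervals, and the last one has length $\tau\ge2^{-n}$. By \eqref{scales}, $d_\tau(y,\xi_1)\le2^{rn/2}\rho\le\delta$. Using Lemma \ref{L:good}, we replace the path on the last interval by a step which ends at $y$, and on every other interval by a step with the same end points. This gives $\sN\le n$, a contradiction. Thus \eqref{smallball} follows from Proposition \ref{P:tree}.

We have $\mu(D)\ge c\rho^NV(y)$, and by Lemma \ref{L:C1} the oscillation of $p(x,\cdot,1)$ on $D$ is at most $C\rho/V(y)$. Comparing $p(x,y,1)$ with its average over $D$, and recalling the choice of $A$, we find
\[
V(y)\,p(x,y,1)\le C\rho^{-N}e^{-An}+C\rho\le Ce^{-2n}.
\]
By Lemma \ref{L:C1}, the resulting bound holds for $n=0$ as well. If $\sN=\infty$, we conclude that $p(x,y,1)=0$. Otherwise we take $n=\sN-1$, and note that \eqref{vol} gives
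\[
V(x)\le e^{C(1+\sqrt{\la_0\sN})}V(y)\le C'e^{\sN}V(y).
\]
Hence $V(x)\,p(x,y,1)\le Ce^{-\sN}$, and Theorem \ref{T:main} is proved. \qed

\section{Gaussian estimates and local controllability}\label{sec6}

We now return to the control energy $\sE$, and determine the operators for which \eqref{gauss} survives up to constants. Steps do not appear in the statement.

\begin{theorem}\label{T:gauss}
Assume \emph{(H)}. For all $x,y\in M$ and $0<t\le T$ one has
\begin{equation}\label{gup}
p(x,y,t)\le\frac C{V(x,t)}\,e^{-c\,\sE(x,y,t)}.
\end{equation}
Moreover, the following are equivalent, where in each case $c_0,C_0>0$ are independent of $x,y\in M$ and $0<t\le T$:
\begin{itemize}
\item[(i)] $p(x,y,t)\ge c_0V(x,t)^{-1}e^{-C_0\sE(x,y,t)}$;
\item[(ii)] $p(x,e^{tX_0}x,t)\ge c_0V(x,t)^{-1}$;
\item[(iii)] $\sE(x,y,t)\le C_0$ whenever $d_t(y,e^{tX_0}x)\le c_0$.
\end{itemize}
\end{theorem}

\begin{proof}
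Since $\sE\le\la_0\sN_{\la_0}$, \eqref{gup} follows from Theorem \ref{T:main}. It is obvious that (i) implies (ii). If (ii) holds, then by Lemma \ref{L:C1} and \eqref{vol} we have $V(x,t)p(x,y,t)\ge c_0/2$ whenever $d_t(y,e^{tX_0}x)$ is small enough. Thus (iii) follows from \eqref{gup}.

Assume (iii). We claim that there exist $\theta\in(0,1/2)$ and $\la_1\geq\la_0$ such that the end points of any trajectory of energy at most $\theta$, and of duration at most $T$, are joined by one $\la_1$-step of the same duration. Granting this, we cut a nearly optimal control into pieces of energy at most $\theta$. This gives $\sN_{\la_1}\le1+\sE/\theta$, and (i) follows from Theorem \ref{T:main}.

To prove the claim we scale the duration to one. Integrating \eqref{duhamel} along the segment from $0$ to $h$, we see that
\begin{equation}\label{L1}
d(\Phi_1^h(x),e^{X_0}x)\le C\|h\|_{L^1}\qquad\text{if }\|h\|_2^2\le\la_0.
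\end{equation}
Let $y$ be reached from $x$ with energy at most $\theta$. An interval is good with positive probability, so by Lemma \ref{L:good} at the scale $\theta$ there is a $\la_0$-step of duration $\theta$ from $x$ to some point $x'$. We apply \eqref{L1} to the control which reaches $y$, and to the control of this step extended by zero. Together with \eqref{scales}, this gives
\[
d_{1-\theta}(y,e^{(1-\theta)X_0}x')\le C\sqrt\theta.
\]
We fix $\theta$ so that $C\sqrt\theta\le c_0$. By (iii), $x'$ can be steered to $y$ in the remaining time with energy at most $C_0+1$. The concatenated control has energy at most $\la_0+C_0+1$. Its covariance is at least that of its first part, and hence at least $\la_0^{-1}\theta^rG(x)$. This proves the claim.
\end{proof}

\begin{remark}
When $X_0=0$, condition \emph{(iii)} is the ball-box theorem of \cite{NSW}, and $t\,\sE$ is the square of the Carnot-Carath\'eodory distance. In this case Theorem \ref{T:gauss} gives back the estimates of \cite{JS, KS}.
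\end{remark}

In Aronson's estimates the diffusion matrix affects only the constants. For smooth coefficients this remains true in our setting, whether or not the kernel is Gaussian.

\begin{corollary}\label{C:stable}
Let $M$ be compact and assume \emph{(H)}. Let $\tilde p$ be the kernel of
\[
\sum_{i,j=1}^ma_{ij}X_iX_j+\sum_{i=1}^ma_iX_i+X_0,
\]
where the coefficients are smooth and $(a_{ij})$ is symmetric and positive definite. Then, for $\la\ge\la_0$ and $0<t\le T$,
\[
e^{-C\sN_\la(x,y,t)}\le V(x,t)\,\tilde p(x,y,t)\le Ce^{-c\sN_\la(x,y,t)},
\]
where $V$ and $\sN_\la$ are those of $\sA$, and $c,C$ also depend on the coefficients.
\end{corollary}

\begin{proof}
With $S=(a_{ij})^{1/2}$, the operator has the form $\sum\tilde X_i^2+\tilde X_0$, where $\tilde X_i=\sum S_{ij}X_j$ and $\tilde X_0=X_0+\sum b_jX_j$ for smooth $b_j$. Each commutator in the list of one system is a smooth combination of commutators of the other, of no larger weight. Hence $\tilde G_\tau\asymp G_\tau$ and $\tilde V\asymp V$.

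Consider a $\la$-step $\gamma$ of duration $\tau$, scaled to unit time. The same curve is produced in the new system by the control
\[
\Psi(h)=S(\gamma)^{-1}\big(h-\sqrt\tau\,b(\gamma)\big).
\]
The gradients of $S^{-1}$ and $b$ with respect to $g_\tau$ are bounded. By Lemma \ref{L:flow}, both $\|\Psi(h)\|_2$ and $\|D\Psi(h)\|$ are therefore at most $C(\la)$. The differentials of the end point maps satisfy $L=\tilde L\,D\Psi$, so that $LL^*\le C\tilde L\tilde L^*$. By \eqref{duhamel} and the bounds on the Jacobians, $\gamma$ is a $\la'$-step for the new system, with $\la'=\la'(\la)$. The roles of the two systems can be exchanged. The conclusion follows from Theorem \ref{T:main} and the comparability of the functions $\sN_\la$.
\end{proof}

\section{An explicit estimate for the kinetic Brownian motion}\label{sec7}

A particle which moves at unit speed, and whose direction performs a Brownian motion, has generator
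\begin{equation}\label{kbm}
\sA=\Delta_{\mathbb S^{n-1}}+\langle v,\nabla_x\rangle,\qquad(v,x)\in\mathbb S^{n-1}\times\R^n,\quad n\ge2.
\end{equation}
For $n=2$ this is Mumford's direction process \cite{Mu}, and in general it is known as the kinetic Brownian motion \cite{ABT}. Its kernel vanishes outside a light cone. Two-sided bounds for related polynomial models were proved in \cite{CMP}. We now show that Theorem \ref{T:main} reduces the estimate for \eqref{kbm} to an elementary problem about curves on the sphere.

\begin{theorem}\label{T:kbm}
Let $0<t\le1$, and write $x'-x=(t-\sigma)e$, with $|e|=1$ and $\sigma\le t$. The kernel $p=p((v,x),(v',x'),t)$ of \eqref{kbm} vanishes if $\sigma\le0$. If $\sigma>0$, then
\[
t^{-2n}e^{-C\Theta}\le p\le Ct^{-2n}e^{-c\Theta},\qquad\Theta=\frac\sigma{t^2}+\frac{t^2+|v-e|^4+|v'-e|^4}\sigma,
\]
where $c,C$ depend only on $n$.
\end{theorem}

We write $\Delta_{\mathbb S^{n-1}}$ as the sum of the squares of the fields $v_i\p_{v_j}-v_j\p_{v_i}$, $i<j$. Let $P_v$ be the orthogonal projection onto $v^\perp$, and let $(\zeta,\omega)\in v^\perp\times\R^n$ be a covector. The commutators of weight three give the $x$-directions orthogonal to $v$, and those of weight four give the remaining one. Thus (H) holds with $r=4$, and for $\tau\le1$
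\begin{equation}\label{Gk}
G_\tau(\zeta,\omega)\asymp\tau|\zeta|^2+\tau^3|P_v\omega|^2+\tau^4|\omega|^2,\qquad V\asymp\tau^{2n}.
\end{equation}
A control generates rotations $R_s$ with $\|R_s'\|\le|h(s)|$, and $\Phi_s(v,x)=(R_sv,x+\int_0^sR_uv\,du)$. We put $v_s=R_sv$. Every $H^1$ curve on the sphere is obtained in this way, from a control with $|h(s)|=|\dot v_s|$. Inserting the expression of $\Phi_s$ in \eqref{cov}, we find
\begin{equation}\label{Ck}
\sC(\zeta,\omega)=\int_0^\tau\Big|\zeta-\int_0^sq(u)\,du\Big|^2ds,\qquad q(u)=P_vR_u^*\omega.
\end{equation}
Note that $|q(u)|=|P_{v_u}\omega|$. The next lemma says that the steps are the arcs on which the direction varies by about $\sqrt\tau$.

\begin{lemma}\label{L:kbm}
Let $0<\tau\le1$.
\begin{itemize}
\item[(i)] On a $\la$-step of duration $\tau$ one has $\int_0^\tau|v_s-e|^2ds\ge c\tau^2/\la$ for every unit vector $e$.
\item[(ii)] A trajectory of duration $\tau$ and energy at most one, along which the curve $v_s$ has diameter at least $\ve\sqrt\tau$, is a $\la(\ve)$-step.
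\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $|P_{v_s}e|\le|v_s-e|$. Therefore \eqref{Gk} and \eqref{Ck} give
\[
c\tau^4/\la\le\sC(0,e)\le\tau^2\int_0^\tau|v_s-e|^2ds.
\]

(ii) We may assume $\omega\ne0$. Let $K=\max|q|$. If $K<|\omega|$, then $\langle v_s,\omega\rangle$ does not change sign, and $v_s$ stays within distance $\sqrt2K/|\omega|$ of one of the points $\pm\omega/|\omega|$. In every case, therefore, $\ve\sqrt\tau|\omega|\le3K$. It follows that
\[
|q(u)-q(u')|\le|\omega|\,|u-u'|^{1/2}\le3K\ve^{-1}\big(|u-u'|/\tau\big)^{1/2}.
\]
Hence the component of $q$ in a fixed direction is at least $K/2$ on an interval of length $c(\ve)\tau$, and \eqref{Ck} gives $\sC(\zeta,\omega)\ge c(\ve)\tau^3K^2$. This controls the last two terms of $G_\tau$ in \eqref{Gk}. For the first one we use $\tau|\zeta|^2\le2\sC(\zeta,\omega)+2\tau^3K^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:kbm}]
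By Theorem \ref{T:main} it suffices to show that, for a large fixed $\la$, $\sN_\la=\infty$ if $\sigma\le0$, and $\sN_\la\asymp\Theta$ otherwise.

Consider first a chain of $k$ steps with durations $\tau_j$, and put $E=\int_0^t|\dot v_s|^2ds\le\la k$. Since $\int_0^tv_s\,ds=(t-\sigma)e$, Lemma \ref{L:kbm}(i) gives
\[
2\sigma=\int_0^t|v_s-e|^2ds\ge c\sum_j\tau_j^2\ge ct^2/k.
\]
In particular $\sigma>0$. The vector $e$ minimises the last integral among unit vectors, so that $2\sigma\le\int_0^t|v_s-v|^2ds\le t^2E$. Finally,
\[
\max_s|v_s-e|^2\le2\sigma/t+2\sqrt{2\sigma E}\le C\sqrt{\sigma E}.
\]
These three inequalities show that $\Theta\le Ck$.

For the converse, observe that an arc of great circle, described at constant speed and with energy $E\ge c$, splits into $\lceil E\rceil\le CE$ equal pieces to which Lemma \ref{L:kbm}(ii) applies. It is thus enough to join $v$ to $v'$ by such arcs, with total energy at most $C\Theta$, in such a way that
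\begin{equation}\label{constraints}
\int_0^tP_ev_s\,ds=0,\qquad\int_0^t(1-\langle v_s,e\rangle)\,ds=\sigma.
\end{equation}

Let $\alpha\in[0,\pi]$ be the angle between $v$ and $e$. If $\alpha>0$, we begin with a phase of duration $t_1=\min\{t/12,\sigma/\alpha^2,\alpha^2\}$ on a great circle through $v$ and $e$. In this phase the signed angle from $e$ goes linearly from $\alpha$ to $0$, then to $-\alpha$, and back to $0$, in times $t_1/2$, $t_1/4$ and $t_1/4$. The contribution to the first integral in \eqref{constraints} is zero, and that to the second is at most $t_1\alpha^2/6\le\sigma/6$. Each of the three arcs has energy at least two. Since $2\alpha^2/t\le\sigma/t^2+\alpha^4/\sigma$, their total energy is
\[
10\alpha^2/t_1\le10\big(12\alpha^2/t+\alpha^4/\sigma+1\big)\le C\Theta.
\]
We end with the analogous phase from $e$ to $v'$, run backwards.

There remains a time $\bar t\in[5t/6,t]$, in which a loop based at $e$ must contribute a prescribed amount $\bar\sigma\in[2\sigma/3,\sigma]$ to the second integral. As $\bar\sigma/\bar t\le6/5<1+2/(3\pi)$, there is $\beta\in(0,3\pi/2]$ with
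\[
1-\frac{\sin\beta}\beta=\frac{\bar\sigma}{\bar t},\qquad\text{and hence}\qquad\beta^2\asymp\frac\sigma t.
\]
On a great circle through $e$, we let the angle describe the cycle $0\to\beta\to0\to-\beta\to0$ at constant speed, $l=\lceil t^2/\sigma\rceil$ times. Then \eqref{constraints} holds. Each of the $4l$ arcs has energy $4l\beta^2/\bar t\asymp l\sigma/t^2\ge1$, and their total energy is at most $Cl^2\sigma/t^2\le C\Theta$. This completes the proof.
\end{proof}

\begin{remark}
The term $t^2/\sigma$ is invisible to the control energy. When $v=v'=e$, a single cycle in the above construction gives $\sE\le C\sigma/t^2$, which tends to zero with $\sigma$, whereas $\sN_\la\asymp t^2/\sigma$ tends to infinity. Thus the condition on the covariance cannot be removed from Definition \ref{D:step}, and the equivalent conditions of Theorem \ref{T:gauss} fail for \eqref{kbm}.
\end{remark}

\end{document}
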